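\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ov}{\mathrm{Over}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title{Approximate and Maximal Matchings in Dynamic Graph Streams\\ with Fewer Passes}
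\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assadi, Behnezhad, Konrad, Naidu, and Sundaresan proved that $\Theta(\log\log n)$ passes are necessary and sufficient for a semi-streaming algorithm to find an $O(1)$-approximate maximum matching in a \textbf{dynamic graph stream}. We strengthen their upper bound in two directions.
\begin{itemize}
\item We give a randomized algorithm that finds a \textbf{$(1+\eps)$-approximate maximum weight matching} of a general graph in $O(\eps^{-1}\log\log n)$ passes and $n\cdot\poly(\log n,1/\eps)$ space.

Earlier pass bounds were either at least quadratic in $1/\eps$ or nearly logarithmic in $n$. For $\eps=o(1/\log\log n)$, our bound is new even for insertion-only streams.

\item We give a randomized semi-streaming algorithm that finds a \textbf{maximal matching} in $O(\log\log n)$ passes.

This is optimal, and it improves exponentially on the previous bound of $O(\log n/\log\log n)$.
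\end{itemize}
\end{abstract}

\section{Introduction}

A \textbf{dynamic graph stream} describes a graph $G=(V,E)$ on $n$ known vertices by a sequence of $\poly(n)$ edge insertions and deletions. An algorithm reads the sequence a few times and then solves a problem on the graph that remains. It is a \textbf{semi-streaming} algorithm if it uses $\Ot(n):=n\cdot\poly(\log n)$ bits. When there is an accuracy parameter $\eps$, we allow a further factor of $\poly(1/\eps)$. We study how many passes such algorithms need to find matchings. The relevant earlier work is the following.

\begin{itemize}
\item The filtering algorithm of \cite{LMSV11}, implemented with sketches in \cite{AGM12a}, finds a maximal matching in $O(p)$ passes and $\Ot(n^{1+1/p})$ space. In semi-streaming space this is $O(\log n/\log\log n)$ passes.

\item Ahn and Guha \cite{AG15} find a $(1+\eps)$-approximate maximum weight matching in $O(p/\eps)$ passes and $n^{1+1/p}\cdot\poly(\log n,1/\eps)$ space; see also \cite{A24}. In semi-streaming space this is $O(\eps^{-1}\log n/\log\log n)$ passes.

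\item Assadi, Behnezhad, Konrad, Naidu, and Sundaresan \cite{ABKNS25} find an $O(1)$-approximate matching in $O(\log\log n)$ passes, and prove that $\Omega(\log\log n)$ passes are necessary. By boosting, they get a $(1+\eps)$-approximation in $O(f(\eps)\log\log n)$ passes. Here $f(\eps)$ is $\poly(1/\eps)$ for bipartite graphs and $(1/\eps)^{\Theta(1/\eps^2)}$ for weighted general graphs.

\item In insertion-only streams, $O(\eps^{-2})$ passes suffice for bipartite graphs \cite{ALT21}. Terao \cite{T26} and Chen \cite{C26} recently extended this to general graphs, and Chen handles weights with an extra $\log(1/\eps)$ factor. These algorithms call a maximal or constant-factor matching routine once per iteration. Running them on top of \cite{ABKNS25} thus gives, at best, a bound of $O(\eps^{-2}\log\log n)$.

\item Liu, Naidu, Nguyen, and Sundaresan \cite{LNNS26} prove that $\Omega(\log(1/\eps))$ passes are necessary for constant $\eps$, even without deletions. They point out that the dependence on $\eps$ in dynamic streams is open.
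\end{itemize}

To our knowledge, the situation before this work was therefore:
\begin{quote}
\emph{A $(1+\eps)$-approximation could have linear dependence on $1/\eps$ or optimal dependence on $n$, but not both. The pass complexity of maximal matching lay between $\Omega(\log\log n)$ and $O(\log n/\log\log n)$.}
\end{quote}

\subsection{Our Contributions}

Our first result obtains both dependences at once.

\begin{result}\label{res:apx}
There is a randomized semi-streaming algorithm that finds a $(1+\eps)$-approximate maximum weight matching of a general graph in $O(\eps^{-1}\log\log n)$ passes over a dynamic stream.
\end{result}

The dependence on $n$ is optimal by \cite{ABKNS25}. With space $n^{1+1/p}\cdot\poly(\log n,1/\eps)$ for $p\ge2$, the algorithm takes $O(\eps^{-1}\log p)$ passes, in place of the $O(p/\eps)$ passes of \cite{AG15,A24}. Result~\ref{res:apx} also beats the known insertion-only bounds when $\eps=o(1/\log\log n)$. For $\eps=1/\log n$, for example, it reduces the number of passes from $O(\log^2 n/\log\log n)$ to $O(\log n\log\log n)$.

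Our second result concerns maximality. Applying an approximation algorithm repeatedly to the unmatched vertices does give a maximal matching, but this can take $\log n$ repetitions. We show that maximality needs no asymptotic increase in passes.

\begin{result}\label{res:maximal}
There is a randomized semi-streaming algorithm that finds a maximal matching in $O(\log\log n)$ passes over a dynamic stream.
\end{result}

A maximal matching is a $2$-approximation, so the lower bound of \cite{ABKNS25} applies to it. Hence the pass complexity of maximal matching in dynamic streams is $\Theta(\log\log n)$.

\begin{remark}
We do not prove that the factor $1/\eps$ in Result~\ref{res:apx} is necessary. The $\poly(\log n,1/\eps)$ factor in our space bound has higher degree than in \cite{A24,C26,T26}. We do not optimize it, and we make no claims about running time.
\end{remark}

\subsection{Our Techniques}

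Both algorithms describe a fractional matching by one number per vertex, and learn these numbers from the subgraph induced by a random set of vertices. Vertex sampling was used for matchings in the round compression algorithms of \cite{CLMMOS18,GGKMR18}, and for greedy independent sets in \cite{ACGMW15,ABKNS25}. Those works simulate an iterative process on the sample. We instead solve a system of equations on the sample, and a maximum principle bounds the error at \emph{every} vertex.

\paragraph{Approximate matching.} We run Nesterov's accelerated method on a smoothed dual \cite{N83,N05}. The main new ingredient is the smoothing. It is a sum of $O(\log\log n)$ terms, each of which controls the degrees seen by the one below it, so that a gradient costs $O(1)$ passes. Odd-set constraints are enforced only on a sparse stored subgraph, as they are, by different means, in \cite{C26,T26}. The final rounding by sampling is standard; see, e.g., \cite{CST25}.

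\paragraph{Maximal matching.} We reduce the maximum degree from $\Delta$ to $\Delta^{11/12}$ in five passes. This outline, including a clean-up by filtering, follows the massively parallel algorithm of \cite{BHH19}. That algorithm examines many induced subgraphs at once, which we cannot store. We use a single sample to compute a fractional matching of product form, as in matrix scaling and proportional allocation \cite{AZM18}. We round it by adapting an argument of Goel, Kapralov, and Khanna \cite{GKK09}, who used Bencz\'ur--Karger sampling \cite{BK96} to preserve perfect matchings in regular bipartite graphs.

\section{Technical Overview}

This section is informal, and the proofs do not depend on it.

\subsection{Overview of the Approximation Algorithm}

Consider an unweighted graph. At time $t$, each edge is worth $t$ and pays the prices of its endpoints. Ask for the fractional matching that maximizes profit minus a quadratic penalty on vertex loads. The optimum is a smooth function of the prices, so an accelerated method finds good prices in $O(1/\eps)$ steps. However, each step now requires solving a matching problem on the whole graph.

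There are two cases in which we can solve this problem in $O(1)$ passes. If the profitable edges have small degree, we store them. If every edge has capacity $1/D$ and the profitable edges have degree about $D^2$, we sample vertices at rate about $1/D$. The sample then induces about $n$ edges, and it is large enough to estimate every load.

We use both cases. Scale $0$ has no capacities, and scales $j=1,\dots,k$ have capacities $1/D_j$, where $D_{j+1}=D_j^2$ and $k=O(\log\log n)$. Each scale solves its own copy of the problem, with shared prices. Every edge is worth a constant more at scale $j+1$ than at scale $j$. We arrange that an edge about to become profitable at scale $j$ is already saturated at scale $j+1$. Loads are bounded, so each vertex has only about $D_{j+1}=D_j^2$ such edges, which is the condition that scale $j$ needs.

The obstacle is that the load penalty may keep a very profitable edge unsaturated. We remove this possibility by a \emph{repair step}, which moves large penalties into the prices and never increases the potential. The differences between scales and the smoothness constant each cost $O(k)$ per matched edge. Since an edge is worth $T$ at the final time $T$, it suffices to take $T=k/\eps$.

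\subsection{Overview of the Maximal Matching Algorithm}

To reduce degrees polynomially, we must match all but $n/\Delta^{\Omega(1)}$ vertices of a set that covers most edges. This requires accuracy $\Delta^{-\Omega(1)}$, while we have only $\poly(\log n)$ bits per vertex.

We compute the fractional matching to this accuracy by giving it the form $x_{uv}=\lambda\exp(-s_u-s_v)$. A vertex then learns its value $s_v$ from a single counter. Sampling $\Ot(n)$ edges in proportion to $x$ would lose the accuracy. We therefore sample according to both $x$ and the connectivity of the edges. In a bipartite graph, such a sample can be reweighted to reproduce every load exactly.

\section{Preliminaries}

\paragraph{Notation.} Logarithms are in base $2$, and $a_+:=\max(a,0)$. Maxima and inequalities between vectors are coordinatewise. We assume $n$ is large, and $C$ denotes a sufficiently large constant. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. We take union bounds over $\poly(n)$ such events without comment.

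Edge weights $\omega_e$ are integers in $[1,W]$ with $W\le\poly(n)$, and every update carries the weight of its edge. The maximum weight of a matching is $\OPT$. For $x\in\R^E$ we write $x(F):=\sum_{e\in F}x_e$ and $\omega(x):=\sum_e\omega_ex_e$. The \emph{load} of a vertex $v$ is $\sum_{e\ni v}x_e$.

\paragraph{Fractional matchings and cuts.} Let $\MM$ be the convex hull of the matchings of $G$. We use three classical facts. The second is a case of the max-flow min-cut theorem.

\begin{proposition}[\cite{E65}]\label{prop:edmonds}
A vector $x\ge0$ lies in $\MM$ if and only if all loads are at most $1$ and $x(E[U])\le(|U|-1)/2$ for every vertex set $U$ of odd size, where $E[U]$ is the set of edges inside $U$. In bipartite graphs the load constraints suffice.
\end{proposition}

\begin{proposition}\label{prop:hall}
Let $H$ be a bipartite graph with sides $V_L,V_R$, and let $d\in\R^{V_L\cup V_R}_{\ge0}$ satisfy $d(V_L)=d(V_R)$. If $d(X)\le d(N_H(X))$ for all $X\subseteq V_L$, then some nonnegative weighting of the edges of $H$ has load vector $d$.
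\end{proposition}

\begin{proposition}[\cite{KS96}]\label{prop:cuts}
Suppose every cut of a weighted graph on at most $n$ vertices has weight at least $c>0$. For every integer $\alpha\ge1$, at most $n^{2\alpha}$ cuts have weight at most $\alpha c$.
\end{proposition}

\subsection{Concentration Inequalities}

We use the following consequence of Bernstein's inequality.

\begin{proposition}\label{prop:chernoff}
Let $X$ be a sum of independent random variables in $[0,b]$, and let $\theta\in(0,1]$. W.h.p., $|X-\E X|\le\theta\cdot\E X+O(b\log n/\theta)$.
\end{proposition}

\subsection{Sketching and Streaming Toolkit}

A function on edges, or a set of edges, is \emph{known} if it can be evaluated on an edge from its endpoints, its weight, and the memory at the start of the pass. One counter computes the sum of a known function over $E$.

\begin{proposition}\label{prop:tools}
Each of the following can be done w.h.p.\ in one pass over a dynamic stream.
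\begin{enumerate}
\item[(i)] Recover a known subset of $E$ of size at most $m$, in $m\cdot\poly(\log n)$ space.
\item[(ii)] Given a known function $\pi:E\to[0,\poly(n)]$ whose values are multiples of $1/\poly(n)$, draw $N\le\poly(n)$ independent edges with probabilities proportional to $\pi$, in $N\cdot\poly(\log n)$ space.
\item[(iii)] Given a known subgraph with known weights in $[1/\poly(n),1]$, find a weighted graph with $\Ot(n)$ edges that approximates all its cuts within a factor of $3$, in $\Ot(n)$ space.
\end{enumerate}
\end{proposition}

Part (i) is sparse recovery; see \cite[Section 3]{ABKNS25}. For (ii), replace each edge $e$ by a number of copies proportional to $\pi_e$ and run $N$ independent $\ell_0$-samplers \cite{JST11}. Their inverse-polynomial error goes into the failure probability. For (iii), round weights down to powers of two and compute a $(1\pm\frac13)$-sparsifier of each weight class \cite{AGM12b,KLMMS14}.

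\paragraph{Precision.} Real numbers are kept to precision $n^{-C}$ under a fixed rounding rule, so a deletion exactly cancels its insertion. Between passes we solve finite problems and strongly convex programs on stored graphs. Exhaustive search, over a grid in the latter case, does this in space near-linear in the stored data. The functions we evaluate on rounded numbers are $\poly(n)$-Lipschitz, and our estimates tolerate an extra inverse-polynomial error. We therefore suppress rounding from now on.

\section{Solving Balance Equations on a Sample of Vertices}

This section contains the lemma shared by both algorithms. It does not refer to streams.

\begin{definition}\label{def:system}
A \emph{balance system} on a graph, with parameters $\sigma,\kappa>0$, consists of:
\begin{itemize}
\item a continuous $\varphi:\R\to\R$ with $\varphi(0)=0$ and $\varphi(a)-\varphi(b)\ge\sigma(a-b)$ whenever $a\ge b$;
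\item a continuous non-increasing function $h_e:\R\to[0,\kappa]$ for each edge $e$.
\end{itemize}
Its \emph{solution} is the vector $s\in\R^V$ with
\begin{equation}\label{eq:full}
\varphi(s_v)=\sum_{u\in N(v)}h_{uv}(s_u+s_v)\qquad\text{for all }v\in V.
\end{equation}
Let $S$ contain each vertex independently with probability $p$. The \emph{sampled solution} is the vector $s'\in\R^V$ with
\begin{equation}\label{eq:sampled}
\varphi(s'_v)=\frac1p\sum_{u\in N(v)\cap S}h_{uv}(s'_u+s'_v)\qquad\text{for all }v\in V.
\end{equation}
\end{definition}

Both vectors exist and are unique. Indeed, \eqref{eq:full} says that $s$ is a stationary point of the strongly convex function $\sum_v\int_0^{s_v}\varphi-\sum_{uv\in E}\int_0^{s_u+s_v}h_{uv}$. For the same reason, the equations \eqref{eq:sampled} for $v\in S$ have a unique solution, and it depends only on $G[S]$. Each remaining $s'_v$ is then the unique root of an equation in one variable. Both $s$ and $s'$ are nonnegative, because the right-hand sides are.

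\begin{lemma}\label{lem:sample}
Suppose $\varphi(s_v)\le B$ for all $v$, where $B\ge1$, and let $0<\delta\le1/\sigma$. If
\[
p\ge\frac{C\kappa B\log n}{(\sigma\delta)^2},
\]
then w.h.p.\ $\norm{s-s'}_\infty\le\delta$. If the graph has maximum degree at most $\Delta$, then w.h.p.\ $G[S]$ has $\Ot(p^2n\Delta+n)$ edges.
\end{lemma}

\begin{proof}
Let $X_v:=\frac1p\sum_{u\in N(v)\cap S}h_{uv}(s_u+s_v)$. Since $s$ does not depend on $S$, this is a sum of independent variables in $[0,\kappa/p]$ with mean $\varphi(s_v)\le B$. Proposition~\ref{prop:chernoff} with $\theta=\sigma\delta/(2B)$ gives, w.h.p., $|X_v-\varphi(s_v)|\le\sigma\delta$ for all $v$.

Let $d:=\norm{s-s'}_\infty$, and let $v$ be a vertex attaining it. Suppose $s'_v=s_v+d$. Then $s'_u+s'_v\ge s_u+s_v$ for every $u$. As each $h_{uv}$ is non-increasing, \eqref{eq:sampled} gives $\varphi(s'_v)\le X_v$. Hence
\[
\varphi(s_v)+\sigma d\le\varphi(s'_v)\le X_v\le\varphi(s_v)+\sigma\delta,
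\]
so $d\le\delta$. If $s'_v=s_v-d$, the same argument applies with the inequalities reversed.

For the last statement we may assume $\Delta\le n$. W.h.p., $|S|=O(pn+\log n)$ and every vertex has $O(p\Delta+\log n)$ neighbors in $S$. The product of these bounds is $\Ot(p^2n\Delta+n)$.
\end{proof}

\section{Approximate Maximum Weight Matching}

The following theorem formalizes Result~\ref{res:apx}, which is the case $\tau=2$.

\begin{theorem}\label{thm:apx}
Let $\eps\in(0,1)$ and $\tau\in[2,n]$. There is a randomized algorithm that, given a general graph with integer weights in $[1,\poly(n)]$ in a dynamic stream, w.h.p.\ finds a matching of weight at least $(1-\eps)\OPT$. It uses $n\tau\cdot\poly(\log n,1/\eps)$ space and
\[
O\Big(\frac1\eps\cdot\log\frac{2\log n}{\log\tau}\Big)\ \text{passes}.
\]
\end{theorem}

We may assume $E\ne\emptyset$, so that $\OPT\ge\max_e\omega_e\ge1$. We may also assume $\eps\ge1/n$, as otherwise the whole graph fits in memory. By rescaling $\eps$, it suffices to find weight $(1-O(\eps))\OPT$ when $\eps\le10^{-3}$. Set
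\begin{gather*}
\rho:=(\log n/\eps)^4,\qquad D_1:=\tau\rho,\qquad D_{j+1}:=D_j^2,\qquad k:=\min\{j\ge1:D_{j+1}\ge n\},\\
T:=\lceil k/\eps\rceil,\qquad\Lambda:=12(k+1),\qquad b_j:=9(k-j),\qquad q:=\lceil C\log n\rceil,\qquad\delta:=\eps/(32q).
\end{gather*}
Since $D_{j+1}\ge\tau^{2^j}$, we have $k=O(\log(2\log n/\log\tau))$. Also $D_1,\dots,D_k\le\poly(n)$.

\subsection{A Multi-Scale Potential Function}

\paragraph{Weight classes and prices.} For $i\in I:=\{0,\dots,\lfloor\log W\rfloor\}$, \emph{class} $i$ is the set $E_i:=\{e:2^i\le\omega_e<2^{i+1}\}$. For an unweighted graph $I=\{0\}$, and the index $i$ can be ignored throughout. We equip $\R^{V\times I}$ with the inner product
\[
\ip{a}{b}:=\sum_{v,i}2^ia_{v,i}b_{v,i}
\]
and its norm $\norm{\cdot}$. For $x\in\R^E$ and $Y\in\R^{V\times I}$, define
\[
\ell(x)_{v,i}:=\sum_{e\in E_i,\,e\ni v}x_e,\qquad L(x)_{v,i}:=\sum_{i'\ge i}\ell(x)_{v,i'},\qquad(AY)_{v,i}:=\sum_{i'\le i}2^{i'-i}Y_{v,i'}.
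\]
The coordinate $Y_{v,i}$ is the price of the constraint $L(x)_{v,i}\le1$, which every matching satisfies. We have
\begin{equation}\label{eq:basic}
\ip{AY}{\ell(x)}=\ip{Y}{L(x)},\qquad\norm{AY}^2\le12\norm{Y}^2,\qquad\ip{\one}{|L(x)|}\le4\sum_e\omega_e|x_e|.
\end{equation}
The first identity is an exchange of sums. For the second, shifting the class index up by $d$ has operator norm at most $2^{d/2}$. Thus $A$ has norm at most $\sum_{d\ge0}2^{-d/2}=2+\sqrt2<\sqrt{12}$. For the third, an edge $e\in E_i$ contributes to coordinates of total weight $2\sum_{i'\le i}2^{i'}\le4\omega_e$.

The \emph{gain} of $e=uv\in E_i$ at time $t$ and prices $Y$ is
\[
g_e(t,Y):=t\,\omega_e/2^i-(AY)_{u,i}-(AY)_{v,i}.
\]
Gains are non-increasing in $Y$ and grow by less than $2$ per unit of time. By \eqref{eq:basic}, every $x\in\R^E$ satisfies
\begin{equation}\label{eq:gain}
\sum_i2^i\sum_{e\in E_i}g_e(t,Y)\,x_e=t\,\omega(x)-\ip{Y}{L(x)}.
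\end{equation}

\paragraph{Scale $0$.} Define
\[
F_0(t,Y):=\max_{x\in\MM}\ \Big[\sum_i2^i\sum_{e\in E_i}\Big((g_e(t,Y)-b_0)x_e-\tfrac12x_e^2\Big)-\tfrac12\norm{\ell(x)}^2\Big],
\]
and let $x^0$ be the unique maximizer.

\paragraph{Scales $j=1,\dots,k$.} Let $\psi(\alpha):=\min(1,\alpha_+)^q$ and $\Psi(\alpha):=\int_0^\alpha\psi$. The function $\Psi$ is convex, differentiable, non-decreasing, and zero for $\alpha\le0$. Define $F_j(t,Y):=\min_{s\in\R^{V\times I}}J_j(t,Y,s)$, where
\[
J_j(t,Y,s):=\tfrac12\norm{s}^2+\frac1{D_j}\sum_i2^i\sum_{e=uv\in E_i}\Psi\big(g_e(t,Y)-b_j-s_{u,i}-s_{v,i}\big).
\]
Let $s^j$ be the unique minimizer, and for $e=uv\in E_i$ put
\begin{equation}\label{eq:xj}
x^j_e:=\frac1{D_j}\,\psi\big(g_e(t,Y)-b_j-s^j_{u,i}-s^j_{v,i}\big).
\end{equation}
The gradient of $J_j$ in $s$ vanishes at $s^j$, which means
\begin{equation}\label{eq:stationary}
s^j=\ell(x^j)\ge0.
\end{equation}
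If $0\le t\le T$ and $Y\ge0$, then every coordinate of $s^j$ is less than $2T$. Indeed, all gains are below $2T$, so $s^j_{v,i}\ge2T$ would force $\ell(x^j)_{v,i}=0$, contradicting \eqref{eq:stationary}.

Finally, set $F:=\sum_{j=0}^kF_j$ and $x(t,Y):=\sum_{j=0}^kx^j$.

\begin{lemma}\label{lem:F}
Fix $(t,Y)$, and let $x=x(t,Y)$ and $s^1,\dots,s^k$ be as above.
\begin{enumerate}
\item[(a)] $F(t',Y')\ge F(t,Y)+(t'-t)\,\omega(x)-\ip{L(x)}{Y'-Y}$ for all $t',Y'$.
\item[(b)] $F(t,Y+Z)\le F(t,Y)-\ip{L(x)}{Z}+\frac\Lambda2\norm{Z}^2$ for all $Z$.
\item[(c)] If $0\le r\le\max_{j\ge1}(s^j-\one)_+$, then $F(t,Y+r)+\ip{\one}{r}\le F(t,Y)$.
\item[(d)] $F(0,0)=0$. If $Y\ge0$, then $F(T,Y)+\ip{\one}{Y}\ge(T-9k-2)\OPT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We prove the inequality for each $F_j$, with $x^j$ in place of $x$, and sum over $j$. For $j=0$, evaluate the objective of $F_0(t',Y')$ at $x^0$ and use \eqref{eq:gain}. For $j\ge1$, the function $J_j$ is jointly convex, and its gradient in $s$ vanishes at $(t,Y,s^j)$. By \eqref{eq:xj} and \eqref{eq:gain}, its derivative there in the direction $(t'-t,Y'-Y)$ is $(t'-t)\omega(x^j)-\ip{L(x^j)}{Y'-Y}$. This gives the required lower bound on $J_j(t',Y',s)$ for every $s$.

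(b) By \eqref{eq:basic} and the choice of $\Lambda$, it suffices to show for each $j$ that
\[
F_j(t,Y+Z)\le F_j(t,Y)-\ip{\ell(x^j)}{AZ}+\tfrac12\norm{AZ}^2.
\]
For $j\ge1$, evaluate $J_j(t,Y+Z,\cdot)$ at $s^j-AZ$. The arguments of $\Psi$ are unchanged, and expanding $\frac12\norm{s^j-AZ}^2$ with \eqref{eq:stationary} gives the bound.

For $j=0$, let $f$ be the objective of $F_0(t,Y)$. Take any $x'\in\MM$ and let $d:=\ell(x')-\ell(x^0)$. The function $f+\frac12\norm{\ell(\cdot)}^2$ is concave, so optimality of $x^0$ gives $f(x')\le f(x^0)-\frac12\norm{d}^2$. The objective of $F_0(t,Y+Z)$ at $x'$ is therefore
\[
f(x')-\ip{\ell(x')}{AZ}\le f(x^0)-\ip{\ell(x^0)}{AZ}-\ip{d}{AZ}-\tfrac12\norm{d}^2.
\]
The last two terms add up to at most $\frac12\norm{AZ}^2$.

(c) Since $F_0$ is non-increasing in $Y$, we only need to consider $j\ge1$. Evaluate $J_j(t,Y+r,\cdot)$ at $(s^j-r)_+$. We have $Ar+(s^j-r)_+\ge r+(s^j-r)_+\ge s^j$, so no argument of $\Psi$ increases. Hence
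\[
F(t,Y)-F(t,Y+r)\ge\sum_{v,i}2^i\sum_{j=1}^k\frac{(s^j_{v,i})^2-(s^j_{v,i}-r_{v,i})_+^2}{2}.
\]
Every term is nonnegative. If $r_{v,i}>0$, then some $j$ has $s^j_{v,i}\ge r_{v,i}+1$, and its term in the inner sum is $r_{v,i}(s^j_{v,i}-r_{v,i}/2)\ge r_{v,i}$. The right-hand side is thus at least $\ip{\one}{r}$.

(d) At $(0,0)$ all gains are zero and $b_j\ge0$, so every $F_j$ is zero. For the second statement, note that $F_j\ge0$ for $j\ge1$. Evaluate the objective of $F_0(T,Y)$ at the indicator $x^*$ of an optimal matching. Using \eqref{eq:gain}, $L(x^*)\le\one$, and $2^i\le\omega_e$ for $e\in E_i$, the value is at least $T\cdot\OPT-\ip{\one}{Y}-(b_0+\frac12+1)\OPT$.
\end{proof}

\subsection{Evaluating the Gradient in a Dynamic Stream}

Call an edge \emph{active at scale $j$} if $g_e(t,Y)>b_j$. We can approximate $x(t,Y)$ whenever the active edges have small enough degrees.

\begin{definition}
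A point $(t,Y)$ with $0\le t\le T$ and $Y\ge0$ is \emph{tame} if, for every class $i$ and scale $j\in\{0,\dots,k\}$, the edges of $E_i$ active at scale $j$ form a graph of maximum degree at most $2TD_{j+1}$.
\end{definition}

The condition for $j=k$ always holds, since $D_{k+1}\ge n$.

\begin{lemma}\label{lem:query}
Given a tame point $(t,Y)$, a \emph{query} of three passes and $n\tau\cdot\poly(\log n,1/\eps)$ space w.h.p.\ produces the following:
\begin{enumerate}
\item[(i)] vectors $\tilde s^1,\dots,\tilde s^k$ with $\norm{\tilde s^j-s^j}_\infty\le1$;
\item[(ii)] a vector $\tilde x^0\in\MM$ with stored support, and known vectors $\tilde x^j\in[0,1/D_j]^E$ for $1\le j\le k$, whose sum $\tilde x:=\sum_{j=0}^k\tilde x^j$ satisfies
\[
\sum_e\omega_e\,|\tilde x_e-x(t,Y)_e|\le2\eps\,(\omega(\tilde x)+1);
\]
\item[(iii)] the vector $\ell(\tilde x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
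All scales and classes are handled in parallel.

\emph{Scale $0$.} The polytope $\MM$ is closed under decreasing coordinates. Decreasing a positive coordinate of an inactive edge increases the objective, so $x^0$ is supported on active edges. By tameness there are at most $2TD_1n|I|$ of them. We recover them in the first pass and compute $\tilde x^0\in\MM$ with $\norm{\tilde x^0-x^0}_\infty\le n^{-C}$.

\emph{Scale $j\ge1$ and class $i$.} We drop the index $i$ from coordinates. Inactive edges have $x^j_e=0$, because $s^j\ge0$. Equations \eqref{eq:xj} and \eqref{eq:stationary} then say that $s^j$ solves the balance system on the active edges of $E_i$ with
\[
\varphi(\alpha)=\alpha,\qquad h_e(\alpha)=\psi(g_e(t,Y)-b_j-\alpha)/D_j,\qquad\sigma=1,\qquad\kappa=1/D_j.
\]
Draw a fresh vertex sample $S$ at rate $p:=\rho/D_j\le1/2$. Lemma~\ref{lem:sample} applies with $B=2T$, since
\[
2CT\log n/\delta^2=O(\eps^{-3}\log^3n\log\log n)\le\rho.
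\]
So the sampled solution $s'$ is within $\delta$ of $s^j$ in every coordinate. By tameness, the number of active edges inside $S$ is
\[
\Ot(p^2n\cdot2TD_j^2+n)=\Ot(T\rho^2n).
\]
We recover these edges in the first pass and compute $s'_u$ for all $u\in S$.

In the second pass, for every vertex $v$ and every multiple $\theta$ of $\delta/2$ in $[0,2T+1]$, a counter computes
\[
H_v(\theta):=\frac1p\sum_{u\in N(v)\cap S}h_{uv}(s'_u+\theta),
\]
where the sum is over active edges of $E_i$. This takes $O(nT/\delta)$ counters. The function $\theta-H_v(\theta)$ has slope at least $1$ and vanishes at $s'_v\in[0,2T+\delta]$. Let $\tilde s^j_v$ be the smallest grid point at which it is nonnegative. Then $|\tilde s^j_v-s'_v|\le\delta$, so $|\tilde s^j_v-s^j_v|\le2\delta$. This proves (i).

Define $\tilde x^j$ by \eqref{eq:xj} with $\tilde s^j$ in place of $s^j$. Fix an edge $e$, and let $\alpha$ and $\tilde\alpha$ be the exact and approximate arguments of $\psi$. Then $|\alpha-\tilde\alpha|\le4\delta\le1/4$. If $\alpha\le1/4$, both $\psi(\alpha)$ and $\psi(\tilde\alpha)$ are at most $2^{-q}$. Otherwise $\min(1,\tilde\alpha_+)/\min(1,\alpha)$ lies within $16\delta=\eps/(2q)$ of $1$, so $\psi(\tilde\alpha)/\psi(\alpha)$ lies within $\eps$ of $1$. In both cases
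\[
|\tilde x^j_e-x^j_e|\le\eps x^j_e+2^{-q}.
\]

Let $\xi$ be the left-hand side in (ii). Summing over scales and edges, and using $\eps\ge1/n$ and the choice of $C$, we get $\xi\le\eps\,\omega(x(t,Y))+\eps\le\eps(\omega(\tilde x)+\xi+1)$. This implies (ii). The third pass computes $\ell(\tilde x)$ with counters.
\end{proof}

\subsection{The Accelerated Algorithm}

\begin{algorithm}\label{alg:apx}
Start with $Y_0=z_0=0$ in $\R^{V\times I}$. For $t=0,\dots,T-1$:
\begin{enumerate}
\item \textbf{Gradient.} Query the point $(t+1,\,Y_t+z_t)$, and call the resulting edge vector $\tilde x_t$.
\item \textbf{Momentum.} Let $z_{t+1}$ be $z_t+(L(\tilde x_t)-\one)/\Lambda$ with every coordinate clipped to $[0,3]$. Put $Y'_t:=Y_t+z_{t+1}$.
\item \textbf{Repair.} Query the point $(t+1,\,Y'_t)$ to obtain $\tilde s^1,\dots,\tilde s^k$. Put $r_t:=\max_{j\ge1}(\tilde s^j-2\cdot\one)_+$ and $Y_{t+1}:=Y'_t+r_t$.
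\end{enumerate}
Keep the query points and the outputs of all queries, and return the known vector $\bar x:=\frac1T\sum_{t=0}^{T-1}\tilde x_t$.
\end{algorithm}

We condition on the success of every query made at a tame point. The first step is to show that no other points are queried.

\begin{lemma}\label{lem:tame}
Every point queried by Algorithm~\ref{alg:apx} is tame.
\end{lemma}

\begin{proof}
We prove the following statement by induction on $t$.
\begin{quote}
$(*_t)$ For every class $i$ and scale $j\ge1$, the edges $e\in E_i$ with $g_e(t,Y_t)\ge b_j+7$ form a graph of maximum degree at most $2TD_j$.
\end{quote}
For $t=0$ there are no such edges. Assume $(*_t)$. Both queries of iteration $t$ are at points $(t+1,Y)$ with $Y\ge Y_t\ge0$. An edge that is active at scale $j<k$ at such a point satisfies
\[
g_e(t,Y_t)>b_j-2=b_{j+1}+7.
\]
Applying $(*_t)$ to scale $j+1$ shows that both points are tame.

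To prove $(*_{t+1})$, let $s^j$ and $x^j$ refer to the point $(t+1,Y'_t)$. By Lemma~\ref{lem:query}(i), $Ar_t\ge r_t\ge s^j-3\cdot\one$. So every $e=uv\in E_i$ satisfies
\[
g_e(t+1,Y_{t+1})\le g_e(t+1,Y'_t)-s^j_{u,i}-s^j_{v,i}+6.
\]
If the left-hand side is at least $b_j+7$, then the argument of $\psi$ in \eqref{eq:xj} is at least $1$, and $x^j_e=1/D_j$. Since $\ell(x^j)_{v,i}=s^j_{v,i}<2T$, each vertex has at most $2TD_j$ such edges.
\end{proof}

Next we show that $\bar x$ has nearly optimal weight even after paying for its violated constraints. Define
\[
\Ov:=\ip{\one}{(L(\bar x)-\one)_+}.
\]

\begin{lemma}\label{lem:converge}
$\omega(\bar x)-2\cdot\Ov\ge(1-O(\eps))\OPT$.
\end{lemma}

\begin{proof}
Let $P_t:=F(t,Y_t)+\ip{\one}{Y_t}$, and let $x_t:=x(t+1,Y_t+z_t)$ be the exact vector that $\tilde x_t$ approximates. By Lemma~\ref{lem:query}(i), $r_t$ satisfies the hypothesis of Lemma~\ref{lem:F}(c) at the point $(t+1,Y'_t)$. Parts (c), (b), and (a) of Lemma~\ref{lem:F} give, respectively,
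\begin{align*}
P_{t+1}&\le F(t+1,Y'_t)+\ip{\one}{Y_t+z_{t+1}},\\
F(t+1,Y'_t)&\le F(t+1,Y_t+z_t)-\ip{L(x_t)}{z_{t+1}-z_t}+\tfrac\Lambda2\norm{z_{t+1}-z_t}^2,\\
F(t+1,Y_t+z_t)&\le F(t,Y_t)+\omega(x_t)-\ip{L(x_t)}{z_t}.
\end{align*}
Adding the three inequalities,
\[
P_{t+1}-P_t\le\omega(x_t)+\ip{\one-L(x_t)}{z_{t+1}}+\tfrac\Lambda2\norm{z_{t+1}-z_t}^2.
\]
We replace $x_t$ by $\tilde x_t$ on the right. By \eqref{eq:basic}, Lemma~\ref{lem:query}(ii), and $0\le z_{t+1}\le3\cdot\one$, this costs at most $(1+3\cdot4)\cdot2\eps(\omega(\tilde x_t)+1)=26\eps(\omega(\tilde x_t)+1)$.

The vector $z_{t+1}$ minimizes the $\Lambda$-strongly convex function $\ip{\one-L(\tilde x_t)}{z}+\frac\Lambda2\norm{z-z_t}^2$ over the box $[0,3]^{V\times I}$. Hence every $z^*$ in the box satisfies
\[
\ip{\one-L(\tilde x_t)}{z_{t+1}}+\tfrac\Lambda2\norm{z_{t+1}-z_t}^2\le\ip{\one-L(\tilde x_t)}{z^*}+\tfrac\Lambda2\big(\norm{z^*-z_t}^2-\norm{z^*-z_{t+1}}^2\big).
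\]
Sum over $t$ and divide by $T$. Since $P_0=0$ and $z_0=0$,
\[
\frac{P_T}{T}\le(1+26\eps)\,\omega(\bar x)+26\eps-\ip{L(\bar x)-\one}{z^*}+\frac{\Lambda}{2T}\norm{z^*}^2.
\]

Let $z^*_{v,i}=3$ if $L(\bar x)_{v,i}>1$, and $z^*_{v,i}=0$ otherwise. Then $\ip{L(\bar x)-\one}{z^*}=3\cdot\Ov$. By \eqref{eq:basic}, $\norm{z^*}^2\le9\ip{\one}{L(\bar x)}\le36\,\omega(\bar x)$. We also have $\Lambda/T\le24\eps$, and $P_T/T\ge(1-11\eps)\OPT$ by Lemma~\ref{lem:F}(d). Using $\OPT\ge1$,
\[
(1-37\eps)\OPT\le(1+458\eps)\,\omega(\bar x)-3\cdot\Ov\le(1+458\eps)\big(\omega(\bar x)-2\cdot\Ov\big).
\]
The last step holds because $458\eps\le1/2$.
\end{proof}

\subsection{Rounding: Concluding the Proof of Theorem~\ref{thm:apx}}

\paragraph{Removing the overload.} Write $\ell=\ell(\bar x)$ and $L=L(\bar x)$, with $L_{v,i}=0$ for $i>\max I$. The algorithm has both vectors by Lemma~\ref{lem:query}(iii). Each vertex keeps one unit of load, taken from its heaviest classes. Formally, let
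\[
f_{v,i}:=\frac{\min(1,L_{v,i})-\min(1,L_{v,i+1})}{\ell_{v,i}}\in[0,1],
\]
with $f_{v,i}:=1$ when $\ell_{v,i}=0$. For $e=uv\in E_i$, put $y_e:=\bar x_e\cdot\min(f_{u,i},f_{v,i})$.

The load of $v$ under $y$ is at most $\sum_if_{v,i}\ell_{v,i}\le1$. Moreover,
\[
(1-f_{v,i})\ell_{v,i}=(L_{v,i}-1)_+-(L_{v,i+1}-1)_+\le(L_{v,i}-1)_+.
\]
The weight lost is therefore at most $\sum_{v,i}2^{i+1}(L_{v,i}-1)_+=2\cdot\Ov$. By Lemma~\ref{lem:converge}, $\omega(y)\ge(1-O(\eps))\OPT$.

Split $y=y^0+y^+$, where $y^0$ comes from scale $0$ and $y^+$ from the other scales. The vector $y^0$ lies below an average of points of $\MM$, so $y^0\in\MM$, and its support is stored. The vector $y^+$ is known, and $y^+_e\le\sum_{j\ge1}1/D_j\le1/\rho$.

\paragraph{Sampling the small values.} In one more pass, draw $N:=\lceil n\rho\rceil$ edges with probabilities proportional to $y^+$; if $y^+=0$, draw none. The algorithm outputs a maximum weight matching among the drawn edges and the support of $y^0$.

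For the analysis, let each draw add $y^+(E)/N\le1/\rho$ to its edge, and call the resulting vector $\hat y$. Then $\E\hat y=y^+$. Apply Proposition~\ref{prop:chernoff} with $\theta=\eps$, noting that $\log n/(\eps\rho)=o(\eps^2)$. W.h.p.,
\begin{itemize}
\item every load of $y^0+\hat y$ is at most $1+2\eps$;
\item $\hat y_e\le\eps^2$ for every edge $e$;
\item $\omega(\hat y)\ge(1-\eps)\,\omega(y^+)-\eps\max_e\omega_e\ge(1-\eps)\,\omega(y^+)-\eps\OPT$.
\end{itemize}
Let $U$ be a vertex set of odd size. If $|U|\le1/\eps$, then
\[
(y^0+\hat y)(E[U])\le\frac{|U|-1}2+\eps^2\binom{|U|}2\le(1+\eps)\frac{|U|-1}2.
\]
If $|U|>1/\eps$, the bound on loads gives
\[
(y^0+\hat y)(E[U])\le(1+2\eps)\frac{|U|}2\le\frac{1+2\eps}{1-\eps}\cdot\frac{|U|-1}2.
\]
By Proposition~\ref{prop:edmonds}, $\frac{1-\eps}{1+2\eps}(y^0+\hat y)\in\MM$. This vector has weight $(1-O(\eps))\OPT$ and is supported on the stored edges. Hence the output has weight $(1-O(\eps))\OPT$.

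The algorithm makes $6T+1=O(k/\eps)$ passes. It keeps the outputs of $2T$ queries and $N$ draws, which take $n\tau\cdot\poly(\log n,1/\eps)$ space in total. This proves Theorem~\ref{thm:apx}. \qed

\section{Maximal Matching}

The following theorem formalizes Result~\ref{res:maximal}, again with $\tau=2$.

\begin{theorem}\label{thm:maximal}
Let $\tau\in[2,n]$. There is a randomized algorithm that, given a graph in a dynamic stream, w.h.p.\ finds a maximal matching in $O(\log(2\log n/\log\tau))$ passes and $\Ot(n\tau)$ space.
\end{theorem}

The proof has two parts. The first is a lossless rounding lemma for bipartite graphs.

\begin{lemma}\label{lem:round}
Let $\Gamma$ be a known bipartite subgraph of $G$ with stored sides $V_L,V_R$ and known weights $y_e\in[1/\poly(n),1]$. In two passes and $\Ot(n)$ space, we can w.h.p.\ find a subgraph $H\subseteq\Gamma$ that supports a nonnegative vector $y'$ with exactly the same loads as $y$.
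\end{lemma}

The second part uses this lemma to reduce degrees.

\begin{lemma}\label{lem:reduce}
Let $U\subseteq V$ be a stored set such that $G[U]$ has maximum degree at most $\Delta$, where $\log^{24}n\le\Delta\le n$. In five passes and $\Ot(n)$ space, we can w.h.p.\ find a matching $M$ of $G[U]$ such that $G[U\setminus V(M)]$ has maximum degree at most $\Delta^{11/12}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
Start with $U=V$ and $\Delta=n$. While $\Delta>\max(\tau,\log^{24}n)$, apply Lemma~\ref{lem:reduce}, keep the matching, remove its vertices from $U$, and replace $\Delta$ by $\Delta^{11/12}$. Each round multiplies $\log\Delta$ by $11/12$, so there are $O(\log(2\log n/\log\tau))$ rounds. At the end, $G[U]$ has $\Ot(n\tau)$ edges. Recover them in one pass and add a maximal matching of $G[U]$. No edge of $G$ then has two unmatched endpoints.
\end{proof}

\subsection{Lossless Rounding: Proof of Lemma~\ref{lem:round}}

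\paragraph{First pass: levels.} Compute a sparsifier $\hat\Gamma$ of $(\Gamma,y)$ by Proposition~\ref{prop:tools}(iii). Write $y(\partial X)$ and $c(X)$ for the weight of the cut $X$ in $\Gamma$ and in $\hat\Gamma$, so that
\[
y(\partial X)/3\le c(X)\le3\,y(\partial X).
\]
For $X\subseteq Q$, write $c_Q(X)$ for the weight of the cut $X$ in $\hat\Gamma[Q]$.

Fix integers $a_0<a_1$ with $3n2^{a_0}\le\min_ey_e$, $2^{a_1}>3n^2$, and $m:=a_1-a_0=O(\log n)$. Begin with the partition that has a single part. For $a=a_0,\dots,a_1$ in turn, do the following. As long as some part $Q$ has a nonempty proper subset $X$ with $c_Q(X)<2^a$, split $Q$ into $X$ and $Q\setminus X$. Let $\PP_a$ be the partition at the end of step $a$.

Fewer than $n$ splits lead to $\PP_a$, and each cuts weight less than $2^a$. So the weight of $\hat\Gamma$ between parts of $\PP_a$ is less than $n2^a$. The corresponding weight in $\Gamma$ is
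\begin{equation}\label{eq:cross}
\frac12\sum_{Q\in\PP_a}y(\partial Q)\le\frac32\sum_{Q\in\PP_a}c(Q)<3n2^a.
\end{equation}
In particular, no edge of $\Gamma$ crosses $\PP_{a_0}$. Every cut of $\hat\Gamma$ has weight at most $3n^2$, so $\PP_{a_1}$ consists of singletons.

The \emph{level} $a(e)$ of an edge $e$ of $\Gamma$ is the largest $a$ for which $e$ lies inside a part of $\PP_a$. There are $m$ possible levels. Put $\pi_e:=y_e/2^{a(e)}$, which is a known function. Edges of level $a$ cross $\PP_{a+1}$, so \eqref{eq:cross} gives $\sum_e\pi_e\le6nm$.

\paragraph{Second pass: sampling.} Draw $N:=\lceil Cnm^2\log n\rceil$ edges with probabilities proportional to $\pi$, and let $H$ consist of the drawn edges.

Consider a level $a$, a part $Q\in\PP_a$, and a nonempty proper subset $X$ of $Q$. Let $E(a,Q,X)$ be the set of edges of level $a$ between $X\cap V_L$ and $(Q\setminus X)\cap V_R$. Call the triple $(a,Q,X)$ \emph{heavy} if $y(E(a,Q,X))\ge c_Q(X)/(6m)$.

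\begin{claim}\label{clm:hit}
W.h.p., $H$ contains an edge of $E(a,Q,X)$ for every heavy triple $(a,Q,X)$.
\end{claim}

\begin{proof}
By construction, every cut of $\hat\Gamma[Q]$ has weight at least $2^a$. For an integer $\alpha\ge1$, consider the heavy triples with $\alpha2^a\le c_Q(X)<(\alpha+1)2^a$. By Proposition~\ref{prop:cuts}, there are at most $2mn\cdot n^{2\alpha+2}$ of them. Each has $\pi(E(a,Q,X))\ge\alpha/(6m)$, so all draws miss it with probability at most
\[
\exp\Big(-\frac{N\alpha}{36nm^2}\Big)\le n^{-C\alpha/36}.
\]
A union bound over these triples and over $\alpha$ proves the claim.
\end{proof}

\paragraph{Preserving the loads.} Let $d$ be the load vector of $y$, so that $d(V_L)=d(V_R)$. By Proposition~\ref{prop:hall}, it suffices to rule out a set $X\subseteq V_L$ with $d(X)>d(N_H(X))$.

Suppose such a set exists, and put $Z:=X\cup N_H(X)$. The cut $\partial Z$ consists of two sets of edges: the set $E_{\rm out}$ between $X$ and $V_R\setminus N_H(X)$, and the set $E_{\rm in}$ between $V_L\setminus X$ and $N_H(X)$. We have
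\[
y(E_{\rm out})-y(E_{\rm in})=d(X)-d(N_H(X))>0,
\]
and so $y(\partial Z)<2\,y(E_{\rm out})$. The sets $E(a,Q,Z\cap Q)$, over all levels $a$ and all parts $Q\in\PP_a$ that $Z$ splits, partition $E_{\rm out}$. Summing over these pairs $(a,Q)$,
\[
\sum_{a,Q}c_Q(Z\cap Q)\le m\,c(Z)\le3m\,y(\partial Z)<6m\,y(E_{\rm out})=6m\sum_{a,Q}y\big(E(a,Q,Z\cap Q)\big).
\]
Hence some triple $(a,Q,Z\cap Q)$ is heavy. By Claim~\ref{clm:hit}, $H$ contains an edge of $E_{\rm out}$. This contradicts the definition of $N_H(X)$. \qed

\subsection{Degree Reduction: Proof of Lemma~\ref{lem:reduce}}

We work entirely in $G[U]$, and write $G$ for this graph. Set
\[
\gamma:=\Delta^{-1/12}\le\frac1{\log^2n},\qquad\lambda:=\frac1{\gamma\Delta}=\gamma^{11},\qquad p:=\Delta^{-1/2}=\gamma^6.
\]
Consider the balance system with
\[
\varphi(\alpha)=\min(\alpha,1)+\gamma\alpha,\qquad h_e(\alpha)=\lambda\exp(-\alpha_+),\qquad\sigma=\gamma,\qquad\kappa=\lambda.
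\]
Let $s$ be its solution, and let $s'$ be the sampled solution at rate $p$. Since $s'\ge0$, equation \eqref{eq:sampled} reads
\begin{equation}\label{eq:product}
\varphi(s'_v)\exp(s'_v)=\frac\lambda p\sum_{u\in N(v)\cap S}\exp(-s'_u).
\end{equation}

\begin{algorithm}\label{alg:reduce}\leavevmode
\begin{enumerate}
\item Sample $S$, recover $G[S]$ in one pass, and compute $s'_u$ for all $u\in S$.
\item In one pass, compute the right-hand side of \eqref{eq:product} with one counter per vertex, and solve for every $s'_v$. Let $K:=\{v:s'_v\ge2\}$.
\item Place each vertex in $V_L$ or $V_R$ independently and uniformly at random. Give each edge $uv$ between the two sides the weight $y_{uv}:=2\lambda\exp(-s'_u-s'_v)$. Apply Lemma~\ref{lem:round} to obtain $H$. Let $M$ be a matching of $H$ that covers as many vertices of $K$ as possible.
\item In one pass, draw $n\lceil\log^3n\rceil$ independent uniform edges of $G-V(M)$, if it has any. Go through them in order, adding an edge to $M$ whenever both its endpoints are unmatched.
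\end{enumerate}
\end{algorithm}

This takes five passes. Since $p^2\Delta=1$, Lemma~\ref{lem:sample} shows that $G[S]$ has $\Ot(n)$ edges w.h.p., so the space is $\Ot(n)$.

\begin{claim}\label{clm:cover}
There is $\beta=O(\gamma\log n)$ such that the following hold w.h.p.
\begin{enumerate}
\item[(i)] $G-K$ has maximum degree $O(\gamma\Delta)$.
\item[(ii)] The weights $y_e$ lie in $[1/\poly(n),1]$. Under $y$, every load is at most $1+\beta$, and every vertex of $K$ has load at least $1-\beta$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $x_{uv}:=\lambda\exp(-s_u-s_v)$. The load of $v$ under $x$ is $\varphi(s_v)$, and
\[
\varphi(s_v)\le\lambda\Delta\exp(-s_v)=\exp(-s_v)/\gamma.
\]
If $s_v\ge1$, then $\varphi(s_v)\ge1$, which forces $s_v\le\ln(1/\gamma)$. Thus every vertex has $s_v\le\log n$ and $\varphi(s_v)\le1+\gamma\log n\le2$.

Apply Lemma~\ref{lem:sample} with $B=2$ and $\delta=\gamma$. Its hypothesis is $\gamma^6\ge2C\gamma^7\log n$, which holds. So w.h.p.\ $\norm{s-s'}_\infty\le\gamma$.

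Every vertex outside $K$ has $s_v\le3$, so every edge of $G-K$ has $x_e\ge\lambda\exp(-6)$. Loads under $x$ are at most $2$, so the degrees in $G-K$ are $O(1/\lambda)=O(\gamma\Delta)$. This proves (i).

The range of $y_e$ follows from $0\le s'_v\le\log n+1$. Every $v\in K$ has $s_v\ge1$, and hence load at least $1$ under $x$. Now fix any vertex $v$ and its side. Its load under $y$ is a sum of independent variables in $[0,2\lambda]$, and the mean is within a factor $\exp(2\gamma)$ of $\varphi(s_v)$. By Proposition~\ref{prop:chernoff} with $\theta=\gamma$, w.h.p.\ this load differs from $\varphi(s_v)$ by $O(\gamma+\lambda\log n/\gamma)=O(\gamma)$. This proves (ii).
\end{proof}

Let $y'$ be the vector supported on $H$ given by Lemma~\ref{lem:round}. The graph $H$ is bipartite, so $y'/(1+\beta)$ is a convex combination of its matchings. A random matching from this combination covers each vertex of $K$ with probability at least $(1-\beta)/(1+\beta)\ge1-2\beta$. Therefore the matching chosen in Step 3 leaves at most $2\beta n$ vertices of $K$ unmatched.

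After Step 3, each edge of $G-V(M)$ either touches one of these vertices or lies in $G-K$. The number of such edges is thus
\[
m'\le2\beta n\Delta+O(\gamma\Delta n)=O(\gamma\Delta n\log n).
\]

Finally, consider Step 4 and fix a vertex $v$. As long as $v$ is unmatched and has more than $\gamma\Delta$ unmatched neighbors, the next draw matches $v$ with probability at least $\gamma\Delta/m'=\Omega(1/(n\log n))$. If $v$ is in this state at the end, then it was in this state before every draw. The probability of that is at most $\exp(-\Omega(\log^2n))$. By a union bound, w.h.p.\ every unmatched vertex ends with at most $\gamma\Delta=\Delta^{11/12}$ unmatched neighbors. This proves Lemma~\ref{lem:reduce} and completes the proof of Theorem~\ref{thm:maximal}. \qed

\end{document}
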